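\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{indentfirst}

\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fS}{\mathfrak{S}}

\begin{document}

\title{On Shor's channel extension and the maximal violation of additivity
for channels of bounded Schmidt number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In \cite{Sh} Shirokov showed that additivity of the Holevo capacity for a
given pair of channels, under every constraint on the first of them, is
equivalent to asymptotic additivity for sequences of Shor's extensions
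\cite{Shor04} of that channel (see also \cite{HS}). Shor's extension runs the
original channel with probability $1-q$ and a measurement with probability
$q$. This paper deals with two questions left by that result: whether the
passage to the limit is needed, and what happens to additivity when the
measurement is replaced by a channel which keeps some entanglement.

Let $\fP_k$ be the class of channels of Schmidt number at most $k$, that is,
of channels having a Kraus representation with operators of rank at most $k$
\cite{CK}. It contains every channel whose output is a $k$-level system
together with a classical register. The class $\fP_1$ consists of the
entanglement breaking channels \cite{HSR}. Shor \cite{Shor02} proved that
these are additive with every partner. He also bounded the violation of
additivity for a general channel by the entanglement of formation which can
survive it (see also \cite{BEHY}). On $\fP_k$ this gives the bound $\log k$.

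The global additivity conjecture was disproved by Hastings \cite{Has}.
Violations close to one bit \cite{BCN} and unbounded violations
\cite{Wang,CLW1} are now known for channels with large quantum outputs. In
the opposite direction, additivity with every partner holds for channels with
a qubit input, output or environment (see \cite{Wu,Qubit} and the references
there). The closest counterexample to this region that we know is the
explicit channel of Cheng, Lovitz and Wu \cite{CLW2} (see also
\cite{Needle}). Its output is a five-level system with a classical flag, and
the proved violation is about $10^{-3}$ nats. To our knowledge it was not
known whether additivity can fail in $\fP_2$, nor whether the bound $\log k$
is sharp for any $k\geq2$.

We show first that constrained additivity for a pair of channels is inherited
by their extensions with arbitrary entanglement breaking channels. Thus the
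asymptotic condition of \cite{Sh} can be replaced by exact additivity for
every single Shor's extension (theorem 1 and corollary 1). If the added
channel belongs to $\fP_k$, additivity can fail by at most $q\log k$
(proposition 1).

Our main result is that this estimate is sharp for all $q$ and $k$ (theorem 2
and corollary 3). In particular, \textit{the supremum of the violation of
additivity over $\fP_k$ equals $\log k$ for every $k$}, with or without
constraints (corollary 2). So a channel whose output is one qubit and a
classical register, and whose Holevo capacity is arbitrarily small, can raise
the Holevo capacity of a partner by almost one bit. Unlike the example in
\cite{CLW2}, our channels are not explicit, we do not estimate their
dimensions, and the partner is a different channel on which no rank condition
is imposed. All capacities in the paper are one-shot Holevo capacities.

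Several tools are borrowed. Conjugate channels with a maximally entangled
input come from \cite{HW,Has}. Haagerup's inequality \cite{Haa} and strong
convergence were applied to additivity by Collins \cite{Col}, and products of
free groups by Collins and Youn \cite{CY} and by Wang \cite{Wang}. Encryption
which can be undone with the help of a second system is in the spirit of
\cite{BDSS,SS}. The step specific to this paper is a twisted product of many
channels in which a sender without outside entanglement can use only one
factor at a time (lemma 5 and proposition 3).

\section{Exact additivity for channel extensions}

Hilbert spaces are finite dimensional (except in the Appendix) and logarithms
are natural. We write $H$ for the entropy and $S(\cdot\|\cdot)$ for the
relative entropy. For a channel $\Phi:\fS(\cH)\mapsto\fS(\cH')$ and a closed
set $\cA\subset\fS(\cH)$ let
\[
\hat H_\Phi(\rho)=\min_{\sum_i\mu_i\rho_i=\rho}\sum_i\mu_iH(\Phi(\rho_i)),
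\qquad \chi_\Phi(\rho)=H(\Phi(\rho))-\hat H_\Phi(\rho),
\]
and $\bar C(\Phi;\cA)=\max_{\rho\in\cA}\chi_\Phi(\rho)$. The set $\cA$ is
omitted if there is no constraint. Let $\Psi:\fS(\cK)\mapsto\fS(\cK')$ be a
second channel with a constraint $\cB$. Denote by $\cA\otimes\cB$ the set of
states $\sigma$ with partial states $\sigma^\cH\in\cA$ and
$\sigma^\cK\in\cB$. Additivity means that
\begin{equation}\label{add}
\bar C(\Phi\otimes\Psi;\cA\otimes\cB)=\bar C(\Phi;\cA)+\bar C(\Psi;\cB).
\end{equation}
The inequality ``$\geq$'' always holds. The same definitions apply to
channels with an additional classical input $j\in\{1,\dots,d\}$. Their input
states are arrays $\{\rho_j\}_{j=1}^d$ of positive operators of total trace
one, and a pure state has only one nonzero entry.

\textbf{Definition 1.} Let $q\in[0,1]$ and let $\Theta_1,\dots,\Theta_d$ be
entanglement breaking channels on $\fS(\cH)$ with a common output space. The
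channel
\[
\Phi'(\{\rho_j\})=\sum_{j=1}^d\Phi_j(\rho_j),\qquad
\Phi_j=(1-q)\Phi\oplus q\Theta_j,
\]
is called an \textit{entanglement breaking extension} of $\Phi$.

Shor's extension $\widehat\Phi(E,q,d)$, where $0\leq E\leq I$, is the case
$\Theta_j(\rho)=\Tr[\rho(I-E)]\,|0\rangle\langle0|+\Tr[\rho E]\,
|j\rangle\langle j|$. We will use the following facts from \cite{Sh}
(proposition 1, theorem 2 and theorem 1 there).

\begin{description}
\item[(A)] If $\cA$ is convex and $\rho_*$ maximizes $\chi_\Phi$ on $\cA$,
then $S(\Phi(\rho)\|\Phi(\rho_*))\leq\bar C(\Phi;\cA)$ for all $\rho\in\cA$.

\item[(B)] Equality (\ref{add}) holds for $\cA=\{\rho\}$, $\cB=\{\varrho\}$ if
and only if the minimum of $\hat H_{\Phi\otimes\Psi}$ on
$\{\rho\}\otimes\{\varrho\}$ equals $\hat H_\Phi(\rho)+\hat H_\Psi(\varrho)$.

\item[(C)] For fixed $\cB$, equality (\ref{add}) holds for all $\cA$ if and
only if, for all $E$ and $r\geq0$, additivity holds in the limit
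$d\to\infty$ for the unconstrained channels $\widehat\Phi(E,r/\log d,d)$ and
the $\cB$-constrained channel $\Psi$.
\end{description}

Denote the mutual information of the two outputs by
\[
I_{\Phi,\Psi}(\sigma)=H(\Phi(\sigma^\cH))+H(\Psi(\sigma^\cK))
-H(\Phi\otimes\Psi(\sigma)),
\]
and define the defect of the pair by
\begin{align*}
\Delta(\Phi,\Psi)&=\max_\sigma\left[\hat H_\Phi(\sigma^\cH)
+\hat H_\Psi(\sigma^\cK)-\hat H_{\Phi\otimes\Psi}(\sigma)\right]\\
&=\max_{\sigma\ \mathrm{pure}}\left[I_{\Phi,\Psi}(\sigma)
-\chi_\Phi(\sigma^\cH)-\chi_\Psi(\sigma^\cK)\right].
\end{align*}
Pure states suffice because $\hat H_\Phi$ and $\hat H_\Psi$ are convex. The
defect is nonnegative and bounds the violation of additivity of the minimum
output entropy $H_{\min}$. By subadditivity of the entropy it also bounds the
difference of the two sides of (\ref{add}). By (B), it vanishes exactly when
(\ref{add}) holds for all constraints.

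The next lemma is a form of the bound in \cite{Shor02}.

\textbf{Lemma 1.} If $\Theta\in\fP_k$ and $\sigma$ is pure, then
$I_{\Theta,\Psi}(\sigma)\leq\chi_\Psi(\sigma^\cK)+\log k$.

\textit{Proof.} The Kraus operators of $\Theta$ turn $\sigma$ into an
ensemble $\{\mu_x,\sigma_x\}$ of pure states of Schmidt rank at most $k$. Let
$\sigma_x^\cK=\sum_l\lambda_{xl}\varrho_{xl}$ be the spectral decompositions.
Adding $x$ to the first output does not decrease the mutual information, so
\[
I_{\Theta,\Psi}(\sigma)\leq H(\Psi(\sigma^\cK))+\log k
-\sum_x\mu_xH(\Id\otimes\Psi(\sigma_x)).
\]
If $\Psi^c$ is complementary to $\Psi$, concavity gives
\[
H(\Id\otimes\Psi(\sigma_x))=H(\Psi^c(\sigma_x^\cK))\geq
\sum_l\lambda_{xl}H(\Psi^c(\varrho_{xl}))
=\sum_l\lambda_{xl}H(\Psi(\varrho_{xl})).
\]
The ensemble $\{\mu_x\lambda_{xl},\varrho_{xl}\}$ has the average
$\sigma^\cK$, and the claim follows. $\triangle$

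\textbf{Proposition 1.} For $\Theta\in\fP_k$ and arbitrary $\Phi$ and $\Psi$,
\[
\Delta((1-q)\Phi\oplus q\Theta,\Psi)\leq(1-q)\Delta(\Phi,\Psi)+q\log k.
\]

\textit{Proof.} Mutual information and the Holevo quantity of a fixed
ensemble are affine under direct sum mixtures. So for
$\Lambda=(1-q)\Phi\oplus q\Theta$ we have
\begin{equation}\label{mix}
I_{\Lambda,\Psi}=(1-q)I_{\Phi,\Psi}+qI_{\Theta,\Psi},\qquad
\chi_\Lambda\geq(1-q)\chi_\Phi.
\end{equation}
Now apply lemma 1 and the second expression for $\Delta$. $\triangle$

\textbf{Definition 2.} A closed convex set $\cB$ is \textit{regular} for
$\Psi$ if either $\cB=\fS(\cK)$, or $\chi_\Psi$ attains its maximum on $\cB$
at a state whose support contains the supports of all states in $\cB$.

One-point sets are regular, and so is every convex set with an optimal state
of full rank.

\textbf{Theorem 1.} Let $\Phi$ and $\Psi$ be channels and let $\cB$ be
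regular for $\Psi$. Then the following are equivalent:
\begin{enumerate}[(i)]
\item additivity holds for the arbitrarily constrained channel $\Phi$ and the
$\cB$-constrained channel $\Psi$;
\item additivity holds for each unconstrained channel $\widehat\Phi(E,q,d)$
and the $\cB$-constrained channel $\Psi$;
\item additivity holds for each arbitrarily constrained entanglement breaking
extension of $\Phi$ and the $\cB$-constrained channel $\Psi$.
\end{enumerate}

\textit{Proof.} Statement (ii) is a special case of (iii), and it implies (i)
by (C). Assume (i). Let $\varrho_*$ maximize $\chi_\Psi$ on $\cB$ and put
$\omega=\Psi(\varrho_*)$. If $\cB\neq\fS(\cK)$, take $\varrho_*$ as in
definition 2 and replace $\cK$ by its support. We first find an affine
function $\ell$ such that $\ell\leq\bar C(\Psi;\cB)$ on $\cB$ and
\begin{equation}\label{ell}
I_{\Phi,\Psi}(\sigma)+S(\Psi(\sigma^\cK)\|\omega)\leq
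\chi_\Phi(\sigma^\cH)+\ell(\sigma^\cK)\quad\text{for all pure }\sigma.
\end{equation}

Let $\cB=\fS(\cK)$. By (i), the state $\sigma^\cH\otimes\varrho_*$ is optimal
in the convex set $\{\sigma^\cH\}\otimes\cB$. So (A), applied to
$\Phi\otimes\Psi$, gives (\ref{ell}) with $\ell\equiv\bar C(\Psi)$.

In the other case $\varrho_*$ has full rank. Following an idea of Pomeransky
\cite{Pom}, we note that there is only one hermitian operator $L$ such that
$\Tr L\varrho\leq\hat H_\Psi(\varrho)$ for all $\varrho$, with equality at
$\varrho_*$. Indeed, the function
$e(\psi)=\|\psi\|^2H(\Psi(|\psi\rangle\langle\psi|/\|\psi\|^2))$ is
differentiable for $\psi\neq0$. Up to a smooth term it is the sum of the even
$C^1$ function $-s^2\log s^2$ over the singular values of a matrix linear in
$\psi$. The vectors $\psi_i$ of a fixed optimal pure decomposition of
$\varrho_*$ minimize $e(\psi)-\langle\psi|L|\psi\rangle$. This determines the
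vectors $L\psi_i$, and the $\psi_i$ span $\cK$.

For a fixed $\rho$ the function
\[
h_\rho(\varrho)=\min_{\sigma\in\{\rho\}\otimes\{\varrho\}}
\hat H_{\Phi\otimes\Psi}(\sigma)-\hat H_\Phi(\rho)
\]
is convex and does not exceed $\hat H_\Psi$. By (i), additivity holds for the
sets $\{\rho\}$ and $\{\varrho_*\}$, so
$h_\rho(\varrho_*)=\hat H_\Psi(\varrho_*)$ by (B). A supporting functional of
$h_\rho$ at the interior point $\varrho_*$ therefore supports $\hat H_\Psi$.
Hence $h_\rho(\varrho)\geq\Tr L\varrho$ for all $\rho$ and $\varrho$. This
gives (\ref{ell}) with
$\ell(\varrho)=-\Tr\Psi(\varrho)\log\omega-\Tr L\varrho$. Uniqueness of $L$
also shows that the convex function $\hat H_\Psi$ is differentiable at
$\varrho_*$, so $\ell$ is tangent to $\chi_\Psi$ there. Since $\varrho_*$ is
optimal in the convex set $\cB$, we have $\ell\leq\bar C(\Psi;\cB)$ on $\cB$.

For product $\sigma$, (\ref{ell}) says that
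$S(\Psi(\varrho)\|\omega)\leq\ell(\varrho)$ for pure $\varrho$. Averaging
over an optimal decomposition gives
$\chi_\Psi(\varrho)+S(\Psi(\varrho)\|\omega)\leq\ell(\varrho)$ for all
$\varrho$. Together with lemma 1 for $k=1$ and (\ref{mix}), this shows that
(\ref{ell}) holds for each component $\Phi_j$ of an extension $\Phi'$.

Take an ensemble for $\Phi'\otimes\Psi$ consisting of pure states $\sigma_i$
in positions $j_i$, with probabilities $\mu_i$. Let $\hat\rho$ and
$\varrho\in\cB$ be the partial states of its average. Its Holevo quantity is
at most
\begin{multline*}
\sum_i\mu_iS(\Phi_{j_i}\otimes\Psi(\sigma_i)\|\Phi'(\hat\rho)\otimes\omega)\\
\leq\sum_i\mu_i\left[\chi_{\Phi_{j_i}}(\sigma_i^\cH)
+S(\Phi_{j_i}(\sigma_i^\cH)\|\Phi'(\hat\rho))\right]+\ell(\varrho).
\end{multline*}
The last sum is the Holevo quantity of the ensemble for $\Phi'$ obtained by
decomposing each $\sigma_i^\cH$ optimally. So the right side is at most
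$\chi_{\Phi'}(\hat\rho)+\bar C(\Psi;\cB)$, which proves (iii). $\triangle$

We do not claim theorem 1 for a fixed nonregular set $\cB$. When all
constraints are considered together, no regularity is needed.

\textbf{Corollary 1.} Equality (\ref{add}) holds for all $\cA$ and $\cB$ if
and only if every pair $\widehat\Phi(E,q,d)$, $\widehat\Psi(E',q',d')$ is
additive without constraints.

\textit{Proof.} Sufficiency is corollary 2 in \cite{Sh}. Conversely, if
$\Delta(\Phi,\Psi)=0$, then proposition 1 with $k=1$, used on both sides,
gives $\Delta(\Phi_j,\Psi_l)=0$ for all components of the extensions. A pure
input involves only one pair $(j,l)$, so the extensions have zero defect.
$\triangle$

\section{The maximal violation of additivity}

For a channel $\Phi$ with output space $\cH'$ put
\[
\delta(\Phi)=\log\dim\cH'-H_{\min}(\Phi)\geq\bar C(\Phi).
\]
Let $M_k$ be the algebra of $k\times k$ matrices, $C(\mathcal X)$ the algebra
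of functions on a finite set $\mathcal X$, and $\Omega_k$ the standard
maximally entangled state on $\mathbb C^k\otimes\mathbb C^k$. For a channel
$\Theta$ with input space $\mathbb C^k$ let
\[
I_c(\Theta)=H(\Theta(I/k))-H(\Theta\otimes\Id(\Omega_k))
\]
be its coherent information at the chaotic state.

\textbf{Theorem 2.} For every $k\geq2$ and $\varepsilon>0$ there are a finite
set $\mathcal X$, a channel $\Phi$ with output algebra
$C(\mathcal X)\otimes M_k$ and a channel $\Psi$ such that
$\delta(\Phi)\leq\varepsilon$ and
\[
\bar C(\Phi_\Theta\otimes\Psi)\geq\delta(\Psi)+I_c(\Theta)-\varepsilon,
\qquad\text{where }\Phi_\Theta=(\Id\otimes\Theta)\circ\Phi,
\]
for every channel $\Theta$ with input space $\mathbb C^k$.

The proof is given in sections 4 and 5. Since
$\bar C(\Phi_\Theta)\leq\bar C(\Phi)\leq\varepsilon$, the theorem gives
\begin{equation}\label{gap}
\bar C(\Phi_\Theta\otimes\Psi)-\bar C(\Phi_\Theta)-\bar C(\Psi)\geq
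I_c(\Theta)-2\varepsilon.
\end{equation}

\textbf{Corollary 2.} For every $k$, each of the quantities
\begin{gather*}
\Delta(\Phi,\Psi),\qquad\bar C(\Phi\otimes\Psi)-\bar C(\Phi)-\bar C(\Psi),\\
H_{\min}(\Phi)+H_{\min}(\Psi)-H_{\min}(\Phi\otimes\Psi)
\end{gather*}
has supremum $\log k$ over all $\Phi\in\fP_k$ and all $\Psi$.

\textit{Proof.} The upper bound is proposition 1 with $q=1$. For the lower
bound take $\Theta=\Id$ in theorem 2, so that $I_c(\Theta)=\log k$. The third
quantity equals $\delta(\Phi\otimes\Psi)-\delta(\Phi)-\delta(\Psi)$, and
$\delta(\Phi\otimes\Psi)\geq\bar C(\Phi\otimes\Psi)$. $\triangle$

\textbf{Corollary 3.} For every $k\geq2$ and $\varepsilon>0$ there are a
measurement channel $\Lambda$, a channel $\Phi\in\fP_k$ and a channel $\Psi$
such that, for all $q$, additivity fails by at least $q\log k-2\varepsilon$
for the unconstrained channels $(1-q)\Lambda\oplus q\Phi$ and $\Psi$.

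\textit{Proof.} Let $\Pi$ be the complete dephasing of $\mathbb C^k$ and
$\Lambda=\Phi_\Pi$. Apply (\ref{gap}) to $\Theta=(1-q)\Pi\oplus q\,\Id$, for
which $I_c(\Theta)=q\log k$. $\triangle$

Here $\Delta(\Lambda,\Psi)=0$. So the term $q\log k$ in proposition 1 is
optimal, and for no $q>0$ can the entanglement breaking channels in theorem
1(iii) be replaced by the class $\fP_2$. Letting $q$ be small, we also obtain
nonadditive channels arbitrarily close in the diamond norm to measurement
channels.

\section{Some estimates for incompatible measurements}

The symbol $\E$ denotes the uniform average over a finite set. All algebras
below are algebras of matrices, with the normalized trace $\tau$ and the norm
$\|y\|_2=\tau(y^*y)^{1/2}$. A state has the form $\tau(F\,\cdot)$ for a
unique \textit{density} $F$ in the algebra. We put $D(F)=\tau(F\log F)$. This
is the relative entropy with respect to the chaotic state. It is convex,
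$D(F)\leq\|F-1\|_2^2$, and $\delta(\Phi)$ is the maximum of $D$ on the
outputs of $\Phi$.

Let $p\geq3$ be a prime, $\zeta=e^{2\pi i/p}$, and
\[
c_p=\frac{p\log(p-1)}{p-2},\qquad c=c_p+\frac1p.
\]
Then $c\geq1$, and $c-\log p\to0$ as $p\to\infty$. The logarithmic Sobolev
inequality of Diaconis and Saloff-Coste \cite[theorem A.1]{DS} states that
\begin{equation}\label{lsi}
D(f)\leq c_p\bigl(1-(\E\sqrt f)^2\bigr)
\quad\text{for every density $f$ on }\Z_p.
\end{equation}

Let $U_1,\dots,U_M$ be unitaries with $U_a=\sum_{s\in\Z_p}\zeta^sP_a(s)$,
where the $P_a(s)$ are spectral projections. They define a measurement: choose
a label $a\in[M]=\{1,\dots,M\}$ uniformly, measure $U_a$ and report $(a,s)$.
Its output density is $f_\rho(a,s)=p\,\Tr\rho P_a(s)$.

\textbf{Lemma 2.} For all $M$ and $N$ there are such unitaries in a finite
dimensional space for which
\begin{enumerate}[(a)]
\item $\|\sum_aA_a\otimes U_a^t\|\leq3(\sum_a\|A_a\|^2)^{1/2}$ for all
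$N\times N$ matrices $A_a$ and all nonzero $t\in\Z_p$;
\item $D(f_\rho)\leq c/M$ for all states $\rho$.
\end{enumerate}

The proof is in the Appendix. A system with such a measurement will be called
a \textit{site}.

\textbf{Lemma 3.} Let $f$ be the joint output density of $n=\lambda M$ sites
in an arbitrary joint state. Then
\[
\E f\log(f+k^2)\leq\lambda c+\varepsilon_\lambda,\qquad
\varepsilon_\lambda=ke^{-\lambda/4}+\frac{k^2}{2\lambda}.
\]

\textit{Proof.} Since $\log(1+x)\leq\sqrt x$, the left side is at most
$D(f)+k\,\E\sqrt f$. Write $f=f_1\cdots f_n$, where $f_i$ is the conditional
density of the $i$-th result $x_i$ given the earlier ones ($f_i=1$ if they
have probability zero). Put $D_i=\E_{x_i}f_i\log f_i$ and $L=\sum_iD_i$. Then
$D(f)=\E fL$. Property (b), applied to the conditional states, gives
$L\leq\lambda c$.

By (\ref{lsi}) for each label, $D_i\leq2c(1-\E_{x_i}\sqrt{f_i})$. Hence
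$\E_{x_i}\sqrt{f_i}\leq e^{-D_i/(2c)}$. Averaging successively over
$x_n,\dots,x_1$ we get $\E\sqrt f\,e^{L/(2c)}\leq1$. Let $B$ be the set where
$L<\lambda c/2$ and let $\beta=\E f1_B$. Then
\[
D(f)\leq\lambda c-\beta\lambda c/2,\qquad
\E\sqrt f\leq e^{-\lambda/4}+\sqrt\beta,
\]
where the Cauchy--Schwarz inequality was used on $B$. Finally,
$k\sqrt\beta-\beta\lambda c/2\leq k^2/(2\lambda c)\leq k^2/(2\lambda)$.
$\triangle$

The next lemma is an operator version of the known bounds for observables
with prescribed commutation signs \cite{HO,GHG}.

\textbf{Lemma 4.} Let $V_u$ be finitely many unitaries with
$V_uV_v=\omega_{uv}V_vV_u$, where $\omega=(\omega_{uv})$ is a scalar matrix.
For arbitrary operators $Y_u$,
\[
\Bigl\|\sum_uY_u\otimes V_u\Bigr\|^2\leq\|\omega\|\sum_u\|Y_u\|^2
+\sum_{u,v}\|[Y_v,Y_u^*]\|.
\]
In particular, $\sum_u|\Tr\rho V_u|^2\leq\|\omega\|$ for every state $\rho$.

\textit{Proof.} Let $A=\sum_uY_u\otimes V_u$. Since
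$V_vV_u^*=\omega_{uv}V_u^*V_v$,
\[
AA^*=\sum_{u,v}\omega_{uv}(Y_u\otimes V_u)^*(Y_v\otimes V_v)
+\sum_{u,v}[Y_v,Y_u^*]\otimes V_vV_u^*.
\]
The first sum is $K^*(\omega\otimes I)K$, where $K$ is the column with
entries $Y_v\otimes V_v$, and $\|K\|^2\leq\sum_v\|Y_v\|^2$. For the last
statement take the scalars $Y_u=\overline{\Tr\rho V_u}$. $\triangle$

\section{Construction of the channels}

The input will consist of $m$ blocks and an ancilla. Each block contains a
$k$-level system and many sites. The partner encrypts each $k$-level system
and hides the key in the position of the measurement record of the block. The
ancilla makes the blocks mutually exclusive: an input of one channel can make
essentially only one record nonuniform. The first channel outputs a random
block and so is almost useless alone. A maximally entangled input, however,
correlates all the blocks at once.

The parameters are positive integers $\lambda,m,\nu$ and the prime $p$. Put
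$M=p^\nu$ and $n=\lambda M$. Let $v_1,\dots,v_n$ be a list of the vectors of
$\Z_p^\nu$ in which each occurs $\lambda$ times.

\textit{Weyl operators.} Write $k=k_1\cdots k_l$ with prime $k_i$ and put
$G=\bigoplus_i\Z_{k_i}^2$. Let $W_g$, $g\in G$, be the tensor products of the
Weyl operators in dimensions $k_i$. They form an orthonormal basis of $M_k$,
$W_0=I$, and $\E_gW_g^*yW_g=\tau(y)I$.

Given bicharacters $b_{jj'}$ of $G$ for $1\leq j<j'\leq m$, let $\omega_g$ be
the hermitian matrix with unit diagonal and entries $b_{jj'}(g,g)$ above it.
We choose them so that
\begin{equation}\label{bich}
\|\omega_g\|\leq1+(2k^2m^3)^{1/4}\quad\text{for all }g\neq0.
\end{equation}
To see that this is possible, take them independent and uniform in the group
of all bicharacters. Since the $k_i$ are prime, for $g\neq0$ the character
$b\mapsto b(g,g)$ of this group is nontrivial and has mean zero. A closed
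walk $j_1j_2j_3j_4$ contributes to the expectation of $\Tr(\omega_g-I)^4$
only if $j_1=j_3$ or $j_2=j_4$. So $\sum_{g\neq0}\Tr(\omega_g-I)^4$ has
expectation at most $2k^2m^3$, and some choice satisfies (\ref{bich}).

\textit{The input space.} Let $\Gamma=\Z_p^\nu\times G$. For $j<j'$ put
\[
\beta_{jj'}((u,g),(u',g'))=\zeta^{u\cdot u'}b_{jj'}(g,g').
\]
On the ancilla $\mathcal E=\ell^2(\Gamma^m)$ define unitary representations
$\pi_1,\dots,\pi_m$ of $\Gamma$ by
\[
\pi_j(\gamma)|\gamma_1,\dots,\gamma_m\rangle=
\prod_{j'>j}\beta_{jj'}(\gamma,\gamma_{j'})\,
|\gamma_1,\dots,\gamma_j+\gamma,\dots,\gamma_m\rangle.
\]
They satisfy
\begin{equation}\label{comm}
\pi_j(\gamma)\pi_{j'}(\gamma')=\beta_{jj'}(\gamma,\gamma')\,
\pi_{j'}(\gamma')\pi_j(\gamma),\qquad j<j'.
\end{equation}
The input space is
\[
\cH=\mathcal E\otimes\bigotimes_{j=1}^m
\Bigl(\mathbb C^k\otimes\bigotimes_{i=1}^n\cH_{ji}\Bigr).
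\]
The sites $\cH_{ji}$ are chosen one after another by lemma 2, with $N$ equal
to the product of the dimensions of the earlier sites. Take any $r$ distinct
sites with unitaries $U^{(1)}_a,\dots,U^{(r)}_a$, nonzero
$t_1,\dots,t_r\in\Z_p$ and a function $\varphi$ on $[M]^r$. Applying (a)
repeatedly, starting with the latest site, we get
\begin{equation}\label{haag}
\Bigl\|\E_a\,\varphi(a)\,(U^{(1)}_{a_1})^{t_1}\otimes\dots\otimes
(U^{(r)}_{a_r})^{t_r}\Bigr\|\leq(9/M)^{r/2}\|\varphi\|_2.
\end{equation}

\textit{The output of a block.} Let $X=([M]\times\Z_p)^n$ be the set of
records $x=(a,s)$, and let
\[
\fA=C(X)\otimes M_k,\qquad\fA'=C(X^G)\otimes M_k.
\]
We regard their elements as matrix valued functions. A point of $X^G$
consists of $k^2$ records $x_\kappa$, $\kappa\in G$, called slots. For
$\theta=(b,h)\in\Gamma$ consider the transformation which adds $b\cdot v_i$ to
each $s_i$ (in every slot, in the case of $\fA'$) and applies $W_h$ to the
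$k$-level system. In the Heisenberg picture it is a trace preserving
automorphism $\alpha_\theta$ of $\fA$ or $\fA'$, and $\alpha$ is an action of
$\Gamma$. For $\gamma=(u,g)$ define the nondegenerate pairing
$\langle\theta,\gamma\rangle$ by
$\zeta^{b\cdot u}W_h^*W_gW_h=\langle\theta,\gamma\rangle W_g$. We say that $y$
has \textit{charge} $\gamma$ if $\alpha_\theta(y)=\langle\theta,\gamma\rangle
y$ for all $\theta$. Both algebras are orthogonal sums of their subspaces of
fixed charge. The element $\varphi(a)\zeta^{t\cdot s}W_g$ of $\fA$ has charge
$(\sum_it_iv_i,g)$.

Let $N_j:\fA\to\mathfrak B(\cH)$ be dual to the channel which measures the
sites of block $j$ and transmits its $k$-level system. Write
$\pi_j(\gamma)=\sum_\theta\langle\theta,\gamma\rangle Q_j(\theta)$ with
spectral projections $Q_j(\theta)$, and put
\begin{equation}\label{T}
T_j(y)=\sum_\theta N_j(\alpha_\theta(y))\,Q_j(\theta).
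\end{equation}
This map is dual to the channel which also measures $\theta$ on the ancilla,
applies it to the output and forgets it. If $y$ has charge $\gamma$, then
$T_j(y)=N_j(y)\pi_j(\gamma)$.

The encrypting channel $R_*$ from $\fA$ to $\fA'$ chooses $\kappa\in G$
uniformly, writes the record into slot $\kappa$, fills the other slots with
independent uniform records and applies $W_\kappa$ to the $k$-level system.
Its dual is
\[
(Ry)(x)=\E_\kappa\,W_\kappa^*\,\E[\,y\mid x_\kappa=x\,]\,W_\kappa.
\]
The map $R$ commutes with $\alpha$ and is a contraction for $\|\cdot\|_2$.
Since $\E_x(Ry)(x)=\tau(y)I$, it sends traceless elements into
\[
\fA_0=\{y\in\fA:\ \E_xy(x)=0\}.
\]

\textit{The two channels.} The channel $\Phi_0$ chooses $j\in[m]$ uniformly,
applies the channel with dual $T_j$ and reports $j$. Its output algebra is
$C(\mathcal X)\otimes M_k$ with $\mathcal X=[m]\times X$.

For $y\in\fA'$ of charge $\gamma$ put
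$\iota_j(y)=y^{(j)}\otimes\pi_j(\gamma)\in\fA'^{\otimes m}\otimes
\mathfrak B(\mathcal E)$, where $y^{(j)}$ is $y$ in the $j$-th factor. This
defines trace preserving unital $*$-homomorphisms $\iota_j$. By (\ref{comm})
the products $\iota_1(y_1)\cdots\iota_m(y_m)$ span a $*$-algebra $\fC$.
Orthogonality of different charges shows that the linear map
\[
\iota:\ y_1\otimes\dots\otimes y_m\mapsto\iota_1(y_1)\cdots\iota_m(y_m)
\]
is an isometry of $\fA'^{\otimes m}$ onto $\fC$ for $\|\cdot\|_2$. The channel
$\Psi_0$ measures all sites, applies $R_*$ to each block, transmits
$\mathcal E$, and then applies the trace preserving conditional expectation
onto $\fC$. Its output density $F_\rho\in\fC$ is determined by
\begin{equation}\label{Psi}
\tau\bigl(F_\rho\,\iota_1(y_1)\cdots\iota_m(y_m)\bigr)
=\Tr\rho\,T_1(Ry_1)\cdots T_m(Ry_m).
\end{equation}

For $J\subset[m]$ define a linear map $T_J$ on $\fA_0^{\otimes J}$ by
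$T_J(\bigotimes_jy_j)=\prod_{j\in J}T_j(y_j)$, with factors in increasing
order. Put $Z=e^{9p\lambda}$ and $C_0=k\sqrt Z$. These constants do not
depend on $m$ and $\nu$.

\textbf{Lemma 5.} We have $\|T_j(y)\|\leq C_0\|y\|_2$ for $y\in\fA_0$. There
is a number $\eta$, tending to zero as $\nu\to\infty$ with $k,\lambda,p,m$
fixed, such that
\[
\|T_J(y)\|\leq\eta\|y\|_2\quad\text{whenever }|J|\geq2
\text{ and }y\in\fA_0^{\otimes J}.
\]

\textit{Proof.} Let $r=|J|\geq1$. Expand
$y=\sum_{t,g}\varphi_{t,g}(a)\zeta^{t\cdot s}\bigotimes_jW_{g_j}$, where
$t=(t_j)_{j\in J}$, $t_j\in\Z_p^n$ and $g\in G^J$. Then
$\|y\|_2^2=\sum_{t,g}\|\varphi_{t,g}\|_2^2$. Fix $g$, omit it from the
notation and put $\|\varphi\|^2=\sum_t\|\varphi_t\|_2^2$. By (\ref{comm}) each
$\pi_j(0,g_j)$ commutes with each $\pi_{j'}(u,0)$. So the part of $T_J(y)$
corresponding to $g$ is a fixed unitary multiplied by
\[
A=\sum_tY_t\otimes V_{u(t)},\qquad
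Y_t=\E_a\,\varphi_t(a)\bigotimes_{j,i}\bigl(U^{(ji)}_{a_{ji}}\bigr)^{t_{ji}},
\qquad V_u=\prod_{j\in J}\pi_j(u_j,0),
\]
where $u(t)_j=\sum_it_{ji}v_i$. If $t_j=0$ for some $j$, then the average of
$\varphi_t$ over the labels of block $j$ vanishes by the definition of
$\fA_0$, and so $Y_t=0$.

Let $|t|$ be the number of nonzero entries of $t$ and $w_t=(9/M)^{|t|}$.
Averaging first over the labels outside the support of $t$ and using
(\ref{haag}), we get $\|Y_t\|\leq\sqrt{w_t}\,\|\varphi_t\|_2$. Moreover,
\[
\sum_tw_t=(1+9(p-1)/M)^{rn}\leq Z^r.
\]
For $r=1$ this gives $\|A\|\leq\sqrt Z\|\varphi\|$, and summation over $g$
proves the first claim.

Let $r\geq2$. We apply lemma 4 to the operators
$\widetilde Y_u=\sum_{t:\,u(t)=u}Y_t$. A nonzero $t_j\in\Z_p^n$ is obtained
from some $t_j'$ by making one zero entry nonzero. Given $t_j'$ and the
required value of $\sum_it_{ji}v_i$, this can be done in at most
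$(p-1)\lambda$ ways. So the total weight of all $t$ with $u(t)=u$ and all
$t_j\neq0$ is at most $(9p\lambda Z/M)^r$. By the Cauchy--Schwarz inequality,
\[
\sum_u\|\widetilde Y_u\|^2\leq(9p\lambda Z/M)^r\|\varphi\|^2.
\]

The commutation matrix of the $V_u$ is $\omega_{uu'}=\zeta^{B(u,u')}$, where
\[
B(u,u')=\sum_{j<j'}(u_j\cdot u'_{j'}-u'_j\cdot u_{j'}).
\]
The restriction of $B$ to two blocks is nondegenerate, so its radical has at
most $M^{r-2}$ elements. The entry $(\omega\omega^*)_{uu'}$ equals $M^r$ if
$u-u'$ is in the radical and zero otherwise. Hence $\|\omega\|\leq M^{r-1}$.

The operators $Y_t$ and $Y_{t'}^*$ commute unless the supports of $t$ and
$t'$ meet. The total weight of all $t$ whose support contains a given site is
at most $9pZ^r/M$. So the sum of $w_tw_{t'}$ over meeting pairs is at most
$rn(9pZ^r/M)^2$, and the Cauchy--Schwarz inequality gives
\[
\sum_{u,u'}\|[\widetilde Y_u,\widetilde Y_{u'}^*]\|\leq
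2\sum_{t,t'\ \mathrm{meet}}\sqrt{w_tw_{t'}}\,
\|\varphi_t\|_2\|\varphi_{t'}\|_2
\leq18pZ^r\sqrt{r\lambda/M}\,\|\varphi\|^2.
\]
Thus lemma 4 yields
\[
\|A\|^2\leq\left[(9p\lambda Z)^r/M+18pZ^r\sqrt{r\lambda/M}\right]
\|\varphi\|^2.
\]
Since $r\leq m$ and $g$ takes at most $k^{2m}$ values, the second claim
follows. $\triangle$

Taking adjoints if necessary, we obtain in particular
\begin{equation}\label{orth}
\|T_j(y)T_{j'}(y')\|\leq\eta\|y\|_2\|y'\|_2,\qquad
j\neq j',\quad y,y'\in\fA_0.
\end{equation}

\textbf{Proposition 2.} The channel $\Phi_0$ satisfies
\[
\delta(\Phi_0)\leq\frac{C_0^2+k^2\bigl(1+(2k^2m^3)^{1/4}\bigr)}{m}+\eta.
\]

\textit{Proof.} Let $F_j\in\fA$ be the density of the state
$y\mapsto\Tr\rho\,T_j(y)$. Write $F_j-1=z_j+y_j$, where $z_j$ is a constant
traceless matrix and $y_j\in\fA_0$. These terms are hermitian and orthogonal.
The value of $D$ on the output is
\[
\frac1m\sum_jD(F_j)\leq\frac1m\sum_j\left(\|z_j\|_2^2+\|y_j\|_2^2\right).
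\]
For fixed $g$ the unitaries $T_j(W_g)$ have the commutation matrix
$\omega_g$. By lemma 4,
\[
\sum_j\|z_j\|_2^2=\sum_{g\neq0}\sum_j|\Tr\rho\,T_j(W_g)|^2\leq
\sum_{g\neq0}\|\omega_g\|,
\]
and this is estimated by (\ref{bich}). The number $\Sigma=\sum_j\|y_j\|_2^2$
equals $\Tr\rho\sum_jT_j(y_j)$. By lemma 5 and (\ref{orth}),
\[
\Sigma^2\leq\Bigl\|\Bigl(\sum_jT_j(y_j)\Bigr)^2\Bigr\|
\leq(C_0^2+m\eta)\Sigma.
\]
Hence $\Sigma\leq C_0^2+m\eta$. $\triangle$

\textbf{Proposition 3.} For fixed $k,\lambda,p,m$,
\[
\limsup_{\nu\to\infty}\delta(\Psi_0)\leq\lambda c-\log k+\varepsilon_\lambda.
\]

\textit{Proof.} We first bound the output of one block. Then we show that
every output of $\Psi_0$ is close to a mixture of such outputs.

Let $F_{j,\rho}\in\fA'$ be the density of $y\mapsto\Tr\rho\,T_j(Ry)$. We claim
that
\begin{equation}\label{one}
D(F_{j,\rho})\leq\lambda c-\log k+\varepsilon_\lambda.
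\end{equation}
By (\ref{T}), covariance of $R$, and convexity and invariance of $D$, it is
enough to prove this for the density $F$ of a state
$y\mapsto\Tr\rho\,N_j(Ry)$. Its classical marginal is
$\tilde f=k^{-2}\sum_\kappa f(x_\kappa)$, where $f$ is the density of the
record. Since $F\leq k\tilde f$ pointwise, $D(F)\leq\log k+D(\tilde f)$. By
symmetry of the slots and Jensen's inequality,
\[
D(\tilde f)=\E f(x_0)\log\frac{f(x_0)+\sum_{\kappa\neq0}f(x_\kappa)}{k^2}
\leq\E f\log(f+k^2)-2\log k.
\]
So (\ref{one}) follows from lemma 3.

Let $\mathcal S\subset\fC$ be the convex hull of $1$ and of the densities
$\iota_j(F_{j,\rho})$ for all $j$ and $\rho$. It is compact. Every
$F'\in\mathcal S$ satisfies the bound (\ref{one}), and
$\|F'\|_2\leq1+C_0$ by lemma 5.

Take a hermitian $y\in\fC$ with $\|y\|_2\leq1$. Splitting each factor $\fA'$
into scalars and traceless elements gives the orthogonal decomposition
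\[
y=\tau(y)+\sum_j\iota_j(y_j)+\sum_{|J|\geq2}\iota(y_J).
\]
Each $y_j$ is hermitian, because $\tau(y)+\iota_j(y_j)$ is the orthogonal
projection of $y$ onto the $*$-algebra $\iota_j(\fA')$. Put $A_j=T_j(Ry_j)$.
By (\ref{Psi}), the properties of $R$ and lemma 5,
\[
\tau(F_\rho y)\leq\tau(y)+\mu+2^m\eta,
\]
where $\mu$ is the largest eigenvalue of $\sum_jA_j$. On the other hand,
\[
\max_{F'\in\mathcal S}\tau(F'y)=\tau(y)+\mu',
\]
where $\mu'$ is the largest of $0$ and the eigenvalues of $A_1,\dots,A_m$.

We have $\mu\leq\mu'+m\sqrt\eta$. This is clear if $\mu\leq m\sqrt\eta$.
Otherwise let $\xi$ be a unit eigenvector of $\sum_jA_j$ for $\mu$, and choose
$j$ with $\|A_j\xi\|\geq\mu/m$. By (\ref{orth}),
\[
\|(A_j-\mu)A_j\xi\|=\Bigl\|\sum_{j'\neq j}A_jA_{j'}\xi\Bigr\|\leq m\eta.
\]
So $A_j$ has an eigenvalue within $m^2\eta/\mu\leq m\sqrt\eta$ of $\mu$, as
required.

Thus $\tau(F_\rho y)\leq\max_{F'\in\mathcal S}\tau(F'y)+\eta'$ for all such
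$y$, where $\eta'=m\sqrt\eta+2^m\eta$. Taking $y$ in the direction from the
nearest point $F'\in\mathcal S$ to $F_\rho$, we conclude that
$\|F_\rho-F'\|_2\leq\eta'$.

It remains to compare the entropies. For $x,x'\geq0$,
\[
x\log x-x'\log x'\leq x|x-x'|+\sqrt{|x-x'|}.
\]
For $x\geq x'$ this follows from convexity and $1+\log x\leq x$. For $x<x'$ it
follows from superadditivity of $x\log x$ and $-z\log z\leq\sqrt z$. Apply
this to the ordered eigenvalues of $F_\rho$ and $F'$. By the
Hoffman--Wielandt inequality their root mean square difference is at most
$\eta'$. Hence
\[
D(F_\rho)\leq D(F')+(1+C_0+\eta')\eta'+\sqrt{\eta'}.
\]
Since $\eta'\to0$ as $\nu\to\infty$, the proposition is proved. $\triangle$

\textit{Proof of theorem 2.} Choose $\lambda$ with
$\varepsilon_\lambda\leq\varepsilon/3$, and then $p$ with
$\lambda(c-\log p)\leq\varepsilon/3$. This fixes $C_0$. By propositions 2 and
3 we can choose $m$, and then $\nu$, so that
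\begin{equation}\label{deltas}
\delta(\Phi_0)\leq\varepsilon,\qquad
\delta(\Psi_0)\leq\lambda\log p-\log k+\varepsilon.
\end{equation}

Let $\overline\Phi_0$ be the complex conjugate of $\Phi_0$ and let $\Omega$ be
the standard maximally entangled state on $\cH\otimes\cH$, both taken in a
product basis. Apply $\overline\Phi_0\otimes\Psi_0$ to $\Omega$, condition on
the reported block $j$, and restrict the second output to
$\iota_j(\fA')\cong\fA'$. By (\ref{Psi}) the second channel then acts as the
channel with dual $T_j$, followed by $R_*$.

Conjugate projective measurements on $\Omega$ give equal results. So both
sides obtain the same $\theta=(b,h)$, and $\overline W_h\otimes W_h$ leaves
$\Omega_k$ invariant. The conditional state is therefore
$(\Id\otimes R_*)(P\otimes\Omega_k)$, where $P$ is a distribution of two
records $(a,s)$ and $(a',s')$. The labels are independent and uniform, and
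$s_i=s_i'$ whenever $a_i=a_i'$. The mean number of such sites is
$n/M=\lambda$. Hence the relative entropy of $P$ with respect to the uniform
distribution is at least $\lambda\log p$.

Now apply $\Theta$ to the first $k$-level system. Let $\varpi$ denote the
product of $\Theta(I/k)$ with the chaotic state on all other output systems.
For each fixed key $\kappa$ of $R_*$, the relative entropy of the conditional
state with respect to $\varpi$ is at least
\[
\lambda\log p+S\bigl(\Theta\otimes\Id(\Omega_k)\,\|\,
\Theta(I/k)\otimes I/k\bigr)=\lambda\log p+\log k+I_c(\Theta).
\]
Mixing over the $k^2$ keys lowers this by at most $2\log k$. Averaging over
$j$ and using monotonicity of the relative entropy, we obtain
\begin{equation}\label{joint}
S\Bigl(\bigl[(\Id\otimes\Theta)\circ\overline\Phi_0\bigr]\otimes
\Psi_0\,(\Omega)\,\Big\|\,\varpi\Bigr)\geq\lambda\log p-\log k+I_c(\Theta).
\end{equation}

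To pass to capacities we add classical controls, as in \cite{Shor04}. Let
$\Phi$ be $\overline\Phi_0$ with an additional input which is measured and
selects a cyclic shift of $\mathcal X$. Let $\Psi$ be $\Psi_0$ with an
additional input which is measured and selects a Weyl operator on the whole
output space. By concavity of the entropy, $\delta(\Phi)=\delta(\Phi_0)$ and
$\delta(\Psi)=\delta(\Psi_0)$. Feed $\Phi_\Theta\otimes\Psi$ with $\Omega$ and
independent uniform values of the controls. The average output is $\varpi$,
which is invariant under the controls. So the Holevo quantity of this
ensemble equals the left side of (\ref{joint}). Together with (\ref{deltas})
this proves the theorem. $\triangle$

\section{Appendix}

Here we prove lemma 2. Let $z_1,\dots,z_M$ be the generators of the free
product of $M$ copies of $\Z_p$, acting in its left regular representation.
Let $\Pi_a$ be the projection onto the reduced words beginning with a
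nontrivial power of $z_a$. These projections are mutually orthogonal, and
\begin{equation}\label{ping}
(I-\Pi_a)z_a^t(I-\Pi_a)=0,\qquad t\neq0.
\end{equation}
Hence $z_a^t=\Pi_az_a^t+(I-\Pi_a)z_a^t\Pi_a$. For different $a$ the first
terms have orthogonal ranges and the second terms have orthogonal supports.
This standard argument (cf.\ \cite{Haa}) gives (a) for the $z_a$ with the
constant $2$.

Let $P_a(s)$ be the spectral projections of $z_a$. Take a unit vector $\xi$
with output density $f$ and put $\xi_a=(I-\Pi_a)\xi$. By (\ref{ping}),
$\|P_a(s)\xi_a\|^2=\|\xi_a\|^2/p$ for all $s$. Therefore
\[
\|\xi_a\|^2=\sum_s\langle P_a(s)\xi_a|P_a(s)\xi\rangle\leq
\|\xi_a\|\,\E_s\sqrt{f(a,s)}.
\]
So $1-(\E_s\sqrt{f(a,s)})^2\leq\|\Pi_a\xi\|^2$. Averaging (\ref{lsi}) over $a$
gives $D(f)\leq c_p/M$. By convexity and continuity this bound holds on the
closed convex hull $\mathcal F$ of all such densities.

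Now let $U_a=V_aZ_rV_a^*$, where
$Z_r=\mathrm{diag}(1,\zeta,\dots,\zeta^{p-1})\otimes I_r$ and the $V_a$ are
independent Haar unitaries of size $pr$. By the strong asymptotic freeness of
Haar unitaries and deterministic matrices, proved by Collins and Male
\cite{CM}, almost surely
\[
\lim_{r\to\infty}\|Q(U_1,\dots,U_M)\|=\|Q(z_1,\dots,z_M)\|
\]
for every noncommutative polynomial $Q$. Fix such a sequence. It defines an
injective $*$-homomorphism of the $C^*$-algebra generated by the $z_a$ into
$\prod_rM_{pr}/\bigoplus_rM_{pr}$. Such a homomorphism is completely
isometric, so the same relation, with $\limsup$, holds for polynomials with
$N\times N$ matrix coefficients. The functions
$(A_a)\mapsto\|\sum_aA_a\otimes U_a^t\|$ are equicontinuous on the compact set
$\sum_a\|A_a\|^2=1$. Hence (a) holds with the constant $3$ for all large $r$.

Suppose that (b) fails for infinitely many $r$. Then a subsequence of the
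offending densities converges to a density $f$ with $D(f)\geq c/M$. For a
real function $y(a,s)$, the operator $M^{-1}\sum_{a,s}y(a,s)P_a(s)$ is a
hermitian polynomial in the unitaries. Adding a large constant, we see that
the top of its spectrum converges to that of the same polynomial in the
$z_a$. Thus $\E fy\leq\max_{f'\in\mathcal F}\E f'y$ for all $y$, and so
$f\in\mathcal F$. This contradicts $c>c_p$. Hence (b) also holds for all
large $r$. $\triangle$

\end{document}
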